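\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,float}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb CP}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\UU}{\mathrm U}
\newcommand{\OO}{\mathrm O}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Nul}{\operatorname{Nul}}
\newcommand{\Hor}{\operatorname{Hor}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
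\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fL}{\mathfrak L}
\newcommand{\dd}{\mathrm d}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bfseries Deformation classes, Morse index and Jacobi fields of
minimal two-spheres in compact symmetric spaces\par}
\vspace{12pt}
\begin{minipage}{0.90\textwidth}
\footnotesize
\hrule\vspace{5pt}
\noindent\textbf{Abstract}\quad
We prove that two branched minimal two-spheres in a simply connected irreducible
compact symmetric space can be deformed into each other through such spheres
exactly when they are homotopic and have equal area. For the classical spaces we
compute the homotopy groups of the based deformation classes in a range that
grows with the rank. We also obtain a sharp lower bound for the Morse index in
terms of the area in every non-Hermitian space. Finally, we show that $S^2$ and
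$\CP^2$ are the only targets for which all Jacobi fields along all branched
minimal two-spheres are integrable.
\par\smallskip
\noindent\textbf{Keywords}\quad
minimal two-sphere, symmetric space, moduli space, Morse index, Jacobi fields
\par\smallskip
\noindent\textbf{MSC(2020)}\quad 58E20, 53C42, 53C35, 58D15
\par\vspace{6pt}\hrule
\end{minipage}
\end{center}

\section{Introduction}\label{sec:intro}
The branched minimal two-spheres in a Riemannian manifold are its nonconstant
harmonic maps from $S^2$. In a compact symmetric space they can all be built from
holomorphic data \cite{Uhlenbeck,BR,BG}. The constructions divide them into
many families, and do not show which of the spheres can be deformed into one
another.

Small deformations are governed by the Jacobi operator. Along harmonic
two-spheres, all Jacobi fields are integrable when the target is $S^2$
\cite{GW} or $\CP^2$ \cite{LW1}, but not when it is $S^3$ or $S^4$
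\cite{LW2}. Cui--Huang \cite{CuiHuang} and Chen--Huang--Yi \cite{CHY} proved
integrability for the homogeneous minimal spheres in $\CP^n$ and the linearly
full ones in the hyperquadric $Q_n$, and found their index and nullity.
Index bounds in round spheres are due to Ejiri \cite{Ejiri}, Karpukhin
\cite{Karpukhin} and Ball--Madnick \cite{BM}.

The global problem is to find the connected components of the space of harmonic
two-spheres and to describe their topology. In $S^n$, $n\ge3$, the components
are labelled by the area, by work of Verdier \cite{Verdier}, Loo \cite{Loo},
Kotani \cite{Kotani} and Guest--Ohnita \cite{GO}. Their fundamental groups
were computed in \cite{FGKO}. In $\CP^n$ the components are labelled by area and
degree, by Guest--Ohnita \cite{GO} and Crawford \cite{Crawford}. Special classes
of harmonic spheres in other classical spaces were treated by Mukai \cite{Mukai}
and Ohnita \cite{Ohnita}.

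In this paper, we find the components for every compact symmetric space.
A harmonic sphere lifts to the universal cover, is constant in the flat factor
and is harmonic in each of the other factors. We therefore assume throughout that
$M$ is a simply connected irreducible symmetric space of compact type.
Let $\cH(M)$ be the space of harmonic maps $S^2\to M$, with the $C^\infty$
topology. A superscript $*$ denotes the subspace of maps sending $\infty$ to a
fixed point of $M$. We write $\Ind f$ and $\Nul f$ for the index and nullity
of the energy. The energy of $f\in\cH(M)$ equals its area.

Let $\kappa$ be the maximum of the sectional curvature of $M$. A totally geodesic
two-sphere of curvature $\kappa$ is called a \emph{Helgason sphere}.
If $M$ is not Hermitian, a \emph{standard map} of degree $d$ is a rational map of
degree $d$ into a Helgason sphere. If $M$ is Hermitian and is not a complex
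projective space, it contains a totally geodesic product of two complex Helgason
spheres. A \emph{standard map} of bidegree $(d',d'')$ is then holomorphic of
degree $d'$ into the first factor and antiholomorphic of degree $d''$ into the
second. We count $S^2=\CP^1$ as a complex projective space.

\begin{theorem}[Deformation classes]\label{main:components}
Two harmonic maps $S^2\to M$ are joined by a path of harmonic maps if and only if
they are homotopic and have the same area. If $M$ is not a complex projective
space, every component of $\cH(M)$ contains standard maps, and the components
are as follows.

\textup{(i)} If $M$ is not Hermitian, they are the spaces $\cH_d$, $d\ge0$,
of maps of area $4\pi d/\kappa$.

\textup{(ii)} If $M$ is Hermitian, they are the spaces $\cH_{d',d''}$,
$d',d''\ge0$, of maps of area $4\pi(d'+d'')/\kappa$ and degree $d'-d''$.
\end{theorem}

For $\CP^n$ we quote this statement from \cite{GO,Crawford}.
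For $Q_n$, $n\ge3$, it shows that every minimal two-sphere, homogeneous or not,
can be deformed through branched minimal spheres into $Q_2=S^2\times S^2$.

\begin{theorem}[Homotopy groups]\label{main:homotopy}
Suppose that $M$ is not a complex projective space.

\textup{(i)} Each component of $\cH(M)$ has finite abelian fundamental group.
This group is cyclic if $M$ is not Hermitian. It is trivial unless $M$ is one of
$S^n$, $Q_n$, $\Sp(n)$, $\SU(n)/\SO(n)$, $\Sp(n)/\UU(n)$.

\textup{(ii)} Let $M$, $r$ and $\mathcal B$ be as in a row of
Table~\ref{table}, with $r\ge2$. For all degrees and all $k\le2r-2$, the $k$th
homotopy group of $\cH^*_d$, respectively $\cH^*_{d',d''}$, is isomorphic to
$\pi_k(\mathcal B)$.
\end{theorem}

\begin{table}[H]
\centering
\caption{The ten classical series, with $p\le q$. Here $BH$ is the classifying
space of $H$. The last column is used in the proof.}\label{table}
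\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}llll@{}}
\toprule
$M$ & $r$ & $\mathcal B$ & Subdiagram $J$\\
\midrule
$\SU(n)$ & $\lfloor n/2\rfloor$ & $B\UU(d)$ & $A_{2r-1}$\\
$\SO(p+q)/\SO(p)\times\SO(q)$ & $\lfloor (p-1)/2\rfloor$ & $B\UU(d)$ & $A_{2r-1}$\\
$\Sp(p+q)/\Sp(p)\times\Sp(q)$ & $p$ & $B\UU(d)$ & $A_{2r-1}$\\
$\Sp(n)$ & $n$ & $B\OO(d)$ & $C_r$\\
$\SU(n)/\SO(n)$ & $\lfloor (n-1)/2\rfloor$ & $B\OO(d)$ & $C_r$\\
$\mathrm{Spin}(n)$ & $\lfloor (n-3)/2\rfloor$ & $B\Sp(d)$ & $D_{r+1}$\\
$\SU(2n)/\Sp(n)$ & $n-1$ & $B\Sp(d)$ & $D_{r+1}$\\
\midrule
$\SU(p+q)/\mathrm S(\UU(p)\times\UU(q))$ & $\lfloor p/2\rfloor$ &
 $B\UU(d')\times B\UU(d'')$ & $A_{2r-1}\sqcup A_{2r-1}$\\
$\Sp(n)/\UU(n)$ & $\lfloor n/2\rfloor$ & $B\OO(d')\times B\OO(d'')$ & $C_r\sqcup C_r$\\
$\SO(2n)/\UU(n)$ & $\lfloor n/2\rfloor-1$ & $B\Sp(d')\times B\Sp(d'')$ &
 $D_{r+1}\sqcup D_{r+1}$\\
\bottomrule
\end{tabular}
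\end{table}

The deformations that we construct also control the second variation.
For a rational map $g$ onto the unit sphere, let $\iota(g)$ be the index of the
form $\int(|\dd u|^2-|\dd g|^2u^2)\,\dd A$ on functions. Let $\iota(d)$ be the
least value of $\iota(g)$ in degree $d$. By \cite[Section~3]{Karpukhin} and
\cite{EK,MR},
\[
 2d+2-\sqrt{8d+1}\le\iota(d)\le2d-1.
\]
Let $m$ be the multiplicity of the highest restricted root of $M$.

\begin{theorem}[Morse index]\label{main:index}
Suppose that $M$ is not a complex projective space. For every $f\in\cH(M)$ there
is a standard map $f_0$ in the same component with $\Ind f_0\le\Ind f$ and
$\Nul f_0\ge\Nul f$. If $M$ is not Hermitian and $d\ge1$, then
\[
 \min_{f\in\cH_d}\Ind f=(m-1)\,\iota(d).
\]
\end{theorem}

For $S^n$ we have $m=n-1$, and the resulting bound is Karpukhin's.
We have $m=2$ for every compact simple Lie group, $m=3$ for the quaternionic
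Grassmannians and $m=7$ for the Cayley plane. In all these spaces the least index
thus grows linearly with the area, with slope $2(m-1)$ in $d$.

\begin{theorem}[Integrability of Jacobi fields]\label{main:integrability}
All Jacobi fields along all harmonic maps $S^2\to M$ are tangent to smooth
families of harmonic maps if and only if $M$ is $S^2$ or $\CP^2$.
\end{theorem}

The starting idea comes from Guest--Ohnita \cite{GO} and Kotani \cite{Kotani}:
one puts a twistor lift in general position and then applies a one-parameter
group. Ejiri \cite{Ejiri} and Karpukhin \cite{Karpukhin} used it to compare
indices in round spheres. In a general symmetric space a harmonic sphere need not
have a horizontal twistor lift. The flow of Burstall--Guest \cite{BG} produces
one in the limit, but may lose area at finitely many points. We work instead in
the affine flag variety of $M$, to which every harmonic sphere lifts, and use the
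flows obtained by deleting unmarked nodes of the Kac diagram. These flows converge
locally uniformly off a set of complex codimension at least two, which a curve
can be made to avoid.

Section~\ref{sec:setup} describes harmonic two-spheres as curves in the affine
flag variety. Section~\ref{sec:topology} proves a Lefschetz-type theorem for these
curves and deduces Theorems~\ref{main:components} and~\ref{main:homotopy}.
Section~\ref{sec:jacobi} proves Theorems~\ref{main:index}
and~\ref{main:integrability}.

\section{Harmonic two-spheres and affine flag varieties}\label{sec:setup}
Write $M=G/K$, where $G$ is compact and simply connected and $K$ is the fixed
group of an involution $\sigma$. When $M$ is a group, $G=M\times M$ and $\sigma$
exchanges the factors. Let $\fg=\fk\oplus\fm$ be the Cartan decomposition, and set
\[
 \fL=\bigoplus_{j\in\Z}\fL_j,\qquad
 \fL_j=\lambda^j\fk^\C\quad(j\text{ even}),\qquad
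 \fL_j=\lambda^j\fm^\C\quad(j\text{ odd}).
\]
We recall Kac's description of $\fL$; see \cite[Chapter~8]{Kac} and
\cite[Chapter~X, \S5]{Helgason}. Adjoining a centre and a derivation to $\fL$
gives an affine Kac--Moody algebra
$\widehat\fL=\fn^-\oplus\mathfrak h\oplus\fn^+$. Let $I$ be its Dynkin diagram,
$\alpha_i$ its simple roots and $W$ its Weyl group. There is a set $S\subset I$
of \emph{marked nodes}, and there are Chevalley generators with
\[
 e_i\in\fL_1,\quad f_i\in\fL_{-1}\quad(i\in S),\qquad
 e_i,f_i\in\fL_0\quad(i\notin S).
\]
Conjugation with respect to the loops in $\fg$ sends $e_i$ to $-f_i$.
The vectors $f_i$, $i\in S$, are the highest weight vectors of the
$\fk^\C$-module $\fL_{-1}\cong\fm^\C$. Thus $S$ has one element if $M$ is not
Hermitian. If $M$ is Hermitian, it has two, one for $\fm^{1,0}$ and one for
$\fm^{0,1}$. These two nodes are adjacent only for $M=\CP^n$.

Let $\cG$ be the group of Laurent polynomial maps $\gamma:\C^*\to G^\C$ with
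$\gamma(-\lambda)=\sigma\gamma(\lambda)$. Let $\cP$ be the subgroup of maps
regular at $0$, and $\mathcal U$ the subgroup with $\gamma(S^1)\subset G$.
The \emph{affine flag variety} and its projection to $M$ are
\[
 X=\cG/\cP=\mathcal U/K,\qquad \pi:X\to M,\qquad
 \pi(\gamma K)=\gamma(1)K\quad(\gamma\in\mathcal U).
\]
We denote the base point of $X$ by $o$. Fix an embedding $G\subset\SU(n)$ and
put $H_+=\C[\lambda]^n$. The conditions
$\lambda^aH_+\subset\gamma H_+\subset\lambda^{-a}H_+$, $a=1,2,\ldots$, exhibit $X$
as an increasing union of projective varieties \cite{PS}.

Let $V$ be the irreducible $\widehat\fL$-module whose highest weight $\Lambda$ is
the sum of the fundamental weights of the marked nodes, and let $v$ be a highest
weight vector. Let $W^S$ be the set of shortest representatives of the cosets
$wW_{I\setminus S}$. For $w\in W^S$, let $v_w\ne0$ be a vector of weight
$w\Lambda$. We use the following facts from
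\cite[Sections~6.2, 7.1 and~13.2]{Kumar}; for the identification with twisted
loop groups see \cite[Section~9]{PR}.

\begin{theorem}[Affine flag varieties \cite{Kumar,PR}]\label{flag:structure}
The group $\cG$ acts projectively on $V$, and $\gamma\cP\mapsto[\gamma v]$ is a
closed embedding of ind-varieties $X\subset\mathbb P(V)$. If $U^-$ is the group
generated by the root groups of the negative real roots, then
\begin{equation}\label{flag:Birkhoff}
 X=\bigsqcup_{w\in W^S}U^-[v_w].
\end{equation}
\end{theorem}

The \emph{depth} of a weight $\Lambda-\sum k_i\alpha_i$ is $\sum k_i$. We write
$V_{\le h}$ and $V_{\ge h}$ for the sums of the weight spaces of depth at most $h$
and at least $h$. The projective varieties $Y_h=X\cap\mathbb P(V_{\le h})$
exhaust $X$.

A holomorphic map $\varphi:S^2\to Y_h$ is \emph{horizontal} if its local lifts
$F$ to $\cG$ satisfy $F^{-1}\partial F\in\bigoplus_{j\ge-1}\fL_j$.
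This is the closed algebraic condition $\lambda\,\partial(FH_+)\subset FH_+$, and
it is preserved by $\cG$. For $o\in Z\subset X$, let $\Hor(Z)$ be the space of
horizontal holomorphic maps $\varphi:S^2\to Z$ with $\varphi(\infty)=o$.
It carries the direct limit over $h$ of the uniform topologies. The curves of a
fixed degree in $\Hor(Y_h)$ form a quasi-projective variety.

The next proposition is the usual loop group description of harmonic spheres
\cite{Uhlenbeck,DPW,BG}. We include the proof of finiteness, a variant of
Uhlenbeck's, because we need it in families.

\begin{proposition}[Horizontal lifts]\label{flag:lift}
The map $\varphi\mapsto\pi\circ\varphi$ is a homeomorphism $\Hor(X)\to\cH^*(M)$.
\end{proposition}
\begin{proof}
Decompose the Maurer--Cartan form of a local frame of a map $f$ as
$\alpha_\fm'+\alpha_\fk+\alpha_\fm''$, where the primes denote types $(1,0)$
and $(0,1)$. Then $f$ is harmonic if and only if
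\begin{equation}\label{flag:connection}
 \alpha_\lambda=\lambda^{-1}\alpha_\fm'+\alpha_\fk+\lambda\alpha_\fm''
\end{equation}
is flat for all $\lambda\in\C^*$ \cite{DPW}. If $\varphi\in\Hor(X)$, its local
lifts to $\mathcal U$ have Maurer--Cartan forms of this type, so
$\pi\circ\varphi$ is harmonic. Uniformly convergent harmonic maps converge
smoothly, so $\varphi\mapsto\pi\circ\varphi$ is continuous.

Conversely, let $f\in\cH^*(M)$, and use a frame equal to $1$ at $\infty$.
Since $S^2$ is simply connected, the equations $F^{-1}\dd F=\alpha_\lambda$ and
$F(\infty,\lambda)=1$ determine an \emph{extended frame} $F=\sum_jF_j\lambda^j$.
It is twisted, unitary for $|\lambda|=1$ and well defined up to right
multiplication by $K$. It depends continuously on $f$. It remains to bound the
indices $j$ with $F_j\ne0$, locally uniformly in $f$, for then $f\mapsto F\cdot o$
is a continuous inverse.

Write $\alpha_\fm'=A\,\dd z$ and $\alpha_\fm''=B\,\dd\bar z$, and let $D$ be the
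covariant derivative defined by $\alpha_\fk$. Then $D_zF_j=F_{j+1}A$,
$D_{\bar z}F_j=F_{j-1}B$ and $D_{\bar z}A=0$. Hence all $F_j$ are global solutions
of the same linear elliptic equation,
\[
 D_{\bar z}D_zF_j=F_jBA.
\]
By Picard iteration, $F_j$ vanishes to order at least $|j|$ at $\infty$. Suppose
that $f_k\to f$, that $|j_k|\to\infty$, and that the $j_k$th coefficient for $f_k$
is nonzero. After normalization in $L^2$, a subsequence of these coefficients
converges smoothly to a nonzero solution of the equation for $f$. This solution
vanishes to infinite order at $\infty$, which contradicts real analyticity.
\end{proof}

\section{Connected components and homotopy groups}\label{sec:topology}
Section~\ref{sec:retraction} compares $\Hor(X)$ with spaces of curves in
finite-dimensional flag manifolds. Sections~\ref{sec:components}
and~\ref{sec:homotopy} apply the comparison.

\subsection{Retraction onto a flag manifold}\label{sec:retraction}
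Let $S\subset J\subsetneq I$, and let $r\ge1$ be the distance in the Dynkin diagram
from $S$ to $I\setminus J$. A proper subdiagram of an affine diagram has finite
type. Hence $e_i,f_i$, $i\in J$, generate a finite-dimensional semisimple group
$L_J\subset\cG$, and $X_J=L_J\cdot o$ is a flag manifold.

\begin{theorem}[Deleting unmarked nodes]\label{top:Lefschetz}
The pair $(\Hor(X),\Hor(X_J))$ is $(2r-1)$-connected. That is, the inclusion
induces a bijection on $\pi_k$ for $k\le2r-2$ and a surjection for $k=2r-1$.
\end{theorem}

For $t\in\C$, let $\delta_t$ act on the weight space
$V_{\Lambda-\sum k_i\alpha_i}$ by the scalar $t^{\sum_{i\notin J}k_i}$.
Thus $\delta_0$ is a projection. We consider the open set
\[
 \Omega_J=\{[x]\in X:\delta_0x\ne0\}.
\]

\begin{lemma}\label{top:retract}
The set $\Omega_J$ is the union of the cells in \eqref{flag:Birkhoff} with
$w\in W_J$. All other cells have $\ell(w)\ge r+1$. The maps
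$\varphi\mapsto\delta_t\varphi$, $0\le t\le1$, form a deformation retraction of
$\Hor(\Omega_J)$ onto $\Hor(X_J)$.
\end{lemma}
\begin{proof}
Let $w\in W^S$. A positive root $\beta$ with $w\beta<0$ involves a marked simple
root, so
\begin{equation}\label{top:inversion}
 \langle\Lambda,\beta^\vee\rangle>0\qquad(\beta>0,\ w\beta<0).
\end{equation}
Apply the letters of a reduced word for $w$ to $\Lambda$ one at a time.
By \eqref{top:inversion}, a letter $s_i$ subtracts a positive multiple of
$\alpha_i$. Hence $\delta_0v_w=v_w$ if $w\in W_J$, and $\delta_0v_w=0$ otherwise.
An element $u$ of a negative root group either lies in $L_J$ and commutes with
$\delta_0$, or satisfies $\delta_0u=\delta_0$. Thus for each $u\in U^-$ there is
$u'\in L_J$ with $\delta_0u=u'\delta_0$. This proves the first assertion and shows
that $\delta_0(\Omega_J)=X_J$.

Every connected component of the support of $w$ meets $S$, since otherwise some
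reduced word for $w$ would end in an unmarked letter. If $w\notin W_J$, the support
therefore contains a path from $S$ to $I\setminus J$. Such a path has at least
$r+1$ nodes, so $\ell(w)\ge r+1$.

For $t\ne0$, conjugation by $\delta_t$ rescales the Chevalley generators.
On $\cG$ it has the form $\gamma(\lambda)\mapsto a\gamma(c\lambda)a^{-1}$ with
$a\in K^\C$ and $c\in\C^*$. Hence $\delta_t$ preserves $X$, $o$ and horizontality.
The map $(t,[x])\mapsto[\delta_tx]$ is regular on $\C\times(\Omega_J\cap Y_h)$,
takes values in $\Omega_J\cap Y_h$ and fixes $X_J$. Since horizontality is a closed
condition, it is preserved at $t=0$ as well.
\end{proof}

Fix $h$. The operators $\exp(te_i)$, $i\in I$, preserve $V_{\le h}$. They generate
a connected unipotent algebraic group $N\subset\mathrm{GL}(V_{\le h})$, whose Lie
algebra is the image of $\fn^+$. The elements of $N$ are induced by elements of
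$\cP$, so $N$ acts on $\Hor(Y_h)$.

\begin{lemma}\label{top:general-position}
Let $Z\subset Y_h$ be a semialgebraic set of real dimension at most $2r+1$.
Then $gZ\subset\Omega_J$ for all $g$ in a dense subset of $N$.
\end{lemma}
\begin{proof}
Fix $[x]\in Y_h$. We claim that $\{g\in N:[gx]\notin\Omega_J\}$ has complex
codimension at least $r+1$. Let $g_0$ belong to this set and put $y=g_0x$.
By Lemma~\ref{top:retract}, we may write $y=uv_w$ with $u\in U^-$ and
$\ell(w)\ge r+1$. Let $c\le h$ be the depth of $w\Lambda$, and let
$q_c:V\to V/V_{\ge c}$ be the quotient map. Since $U^-$ preserves $V_{\ge c}$,
we have $q_c(y)=0$.

There are $\ell(w)$ positive roots $\beta$ with $w^{-1}\beta<0$. For these,
\eqref{top:inversion} gives $\langle w\Lambda,\beta^\vee\rangle<0$, so the root
vector $e_\beta$ does not annihilate $v_w$. The vectors $e_\beta v_w$ have distinct
weights of depth less than $c$. Hence $\dim q_c(\widehat\fL v_w)\ge\ell(w)$.
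Now $\widehat\fL y=u\widehat\fL v_w$, the element $u$ acts invertibly on
$V/V_{\ge c}$, and $(\fn^-\oplus\mathfrak h)y\subset V_{\ge c}$. Therefore
\[
 \dim q_c(\fn^+y)=\dim q_c(\widehat\fL y)\ge r+1.
\]
Thus $g_0$ is a zero of the map $g\mapsto q_c(gx)$ at which the differential has
rank at least $r+1$. For each $c$, the set of such zeros has codimension at least
$r+1$. There are finitely many values of $c$, and the claim follows.

The semialgebraic set $\{(g,[x])\in N\times Z:[gx]\notin\Omega_J\}$ consequently
has real dimension at most $\dim_\R N-2(r+1)+\dim_\R Z<\dim_\R N$. Its projection
to $N$ is nowhere dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{top:Lefschetz}]
Let $y\mapsto\varphi_y$ be a map $(D^k,\partial D^k)\to(\Hor(X),\Hor(X_J))$ with
$0\le k\le2r-1$. The curves $\varphi_y$ have a fixed degree and lie in some $Y_h$.
Such curves form a semialgebraic set, and those contained in $X_J$ form a closed
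semialgebraic subset. By triangulation and simplicial approximation, we may assume
that $y\mapsto\varphi_y$ is semialgebraic. Then $Z=\bigcup_y\varphi_y(S^2)$ is
semialgebraic of dimension at most $k+2\le2r+1$.

By Lemma~\ref{top:general-position}, there is an arbitrarily short path $g_s$ in
$N$ with $g_0=1$ and $g_1Z\subset\Omega_J$. As $\Omega_J$ is open, we can choose it
so that $g_s\varphi_y\in\Hor(\Omega_J)$ for all $s$ and all $y\in\partial D^k$.
The given map is thus compressible into $\Hor(\Omega_J)$ as a map into the pair
$(\Hor(X),\Hor(\Omega_J))$. Since $\Hor(X_J)$ is a deformation retract of
$\Hor(\Omega_J)$, it is also compressible into $\Hor(X_J)$.
\end{proof}

\subsection{Standard maps and components}\label{sec:components}
We use Helgason's theorem \cite[Chapter~VII, \S11]{Helgason}. It states that $M$
contains totally geodesic spheres of curvature $\kappa$, that any two of the same
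dimension are congruent under $G$, and that their largest dimension is $m+1$.
Their tangent directions are conjugate to that of the highest restricted root,
whose squared length is $\kappa$.
Let $\Rat_d$ be the space of rational maps $S^2\to S^2$ of degree $d$.
Both $\Rat_d$ and $\Rat_d^*$ are connected.

\begin{proof}[Proof of Theorem~\ref{main:components}]
Harmonic maps $S^2\to S^2$ are holomorphic or antiholomorphic, and the case of
$\CP^n$, $n\ge2$, is proved in \cite{GO,Crawford}. For all other $M$ we take $J=S$.
Then $X_S$ is $\CP^1$ if $M$ is not Hermitian, and $\CP^1\times\CP^1$ if it is.

For $i\in S$, the values of $e_i,f_i$ at $\lambda=1$ generate the complexification
of a $\sigma$-invariant subalgebra $\mathfrak{su}(2)\subset\fg$. In the Hermitian
case the two subalgebras commute. Hence $\pi$ immerses $X_S$ as a totally geodesic
round sphere, or as a product of two. The holomorphic tangent space of $X_S$ at
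$o$ is spanned by the $f_i$. In the Hermitian case, $\pi$ is therefore holomorphic
on one factor and antiholomorphic on the other. Let $a$, respectively $a'$ and
$a''$, be the areas of these spheres.

Let $f\in\cH(M)$. Since $G$ is connected, we may assume that $f=\pi\circ\varphi$
with $\varphi\in\Hor(Y_h)$. Apply Lemma~\ref{top:general-position} to
$\varphi(S^2)$, and choose a path $g_s$ in $N$ from $1$ to an element $g_1$ with
$g_1\varphi\in\Hor(\Omega_S)$. The two paths
\begin{equation}\label{top:paths}
 \pi\circ g_s\varphi\quad(0\le s\le1),\qquad
 \pi\circ\delta_tg_1\varphi\quad(1\ge t\ge0)
\end{equation}
are smooth families of harmonic maps, so the energy is constant along them.
They join $f$ to $f_0=\pi\circ\delta_0g_1\varphi$, where $\delta_0g_1\varphi$ is a
holomorphic map into $X_S$.

If $M$ is not Hermitian, this map has a degree $d$, and $f$ has area $ad$.
Thus $a$ is the least area of a nonconstant harmonic sphere. A totally geodesic
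two-sphere has area at least $4\pi/\kappa$, and a Helgason sphere has exactly this
area. Hence $a=4\pi/\kappa$, and $\pi(X_S)$ is a Helgason sphere.

If $M$ is Hermitian, the map has a bidegree $(d',d'')$. The area of $f$ is
$a'd'+a''d''$, and the integral of the K\"ahler form over $f$ is $a'd'-a''d''$.
So $f$ is holomorphic exactly when $d''=0$, and $a'$ is the least area of a
nonconstant holomorphic sphere. Reversing the orientation of $S^2$ gives $a''=a'$.
As before, $a'=4\pi/\kappa$ and both factors are Helgason spheres. A holomorphic
sphere of least area is a projective line and generates $\pi_2(M)$, so $f$ has
degree $d'-d''$.

In both cases $f_0$ is standard, and its degree or bidegree is determined by the
area and the homotopy class of $f$. The holomorphic maps into $X_S$ of any given
degree or bidegree are horizontal and form a nonempty connected space. Thus
$\cH_d$ and $\cH_{d',d''}$ are nonempty and path connected, as are their based
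versions. The area is continuous and takes a discrete set of values, so these
spaces are the components.
\end{proof}

\subsection{Homotopy groups}\label{sec:homotopy}
Suppose that each connected component of $J$ contains exactly one marked node, and
that this node has coefficient one in the highest root of the component. Then the
tangent space of $X_J$ at $o$ lies in $\fL_{-1}$, so every holomorphic curve in
$X_J$ is horizontal. This applies to all subdiagrams used below. The diagrams and
their marked nodes are listed in \cite[Chapter~X, \S5]{Helgason}. For a group, the
marked node is the extra node of the extended Dynkin diagram.

\begin{proof}[Proof of Theorem~\ref{main:homotopy}]
(i) Evaluation at $\infty$ is a fibre bundle over the simply connected space $M$.
So $\pi_1(\cH_d^*)\to\pi_1(\cH_d)$ is onto. By Theorem~\ref{top:Lefschetz} with
$J=S$, so is $\pi_1(\Rat_d^*)\to\pi_1(\cH_d^*)$. The composite factors through
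$\pi_1(\Rat_d)$, which is $\Z/2d$ for $d\ge1$ \cite{Segal} and is trivial for
$d=0$. In the same way $\pi_1(\cH_{d',d''})$ is a quotient of
$\pi_1(\Rat_{d'})\times\pi_1(\Rat_{d''})$.

Outside the five families listed, the diagrams show that each marked node $i$ is
joined by a simple bond to a node $j$ that is adjacent to no other marked node.
For $J=S\cup\{j\}$, the manifold $X_J$ is obtained from $X_S$ by enlarging the
factor of $i$ from $\CP^1$ to $\CP^2$. Based holomorphic maps $S^2\to\CP^2$ of
degree $d$ correspond to triples of monic polynomials of degree $d$ with no common
root. They form the complement of a set of complex codimension two in an affine
space, which is simply connected. Each factor of the fundamental group of
$\Hor(X_S)$ therefore has trivial image.

(ii) In each row of Table~\ref{table}, the diagram contains a subdiagram $J$ of the
stated type whose complement has distance $r$ from $S$. The marked node is the
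middle node of $A_{2r-1}$, the long node of $C_r$ or a spin node of $D_{r+1}$.
Thus $X_J$ is one of
\[
 \UU(2r)/\UU(r)\times\UU(r),\qquad \Sp(r)/\UU(r),\qquad \SO(2r+2)/\UU(r+1),
\]
or a product of two copies of it. By Theorem~\ref{top:Lefschetz}, it suffices to
compute $\pi_k$, $k\le2r-2$, for based holomorphic spheres of degree $d\ge1$ in
these three spaces. The calculation is standard; compare \cite{CLS}.

In the affine chart centred at $o$, such a sphere is a rational $\rho\times\rho$
matrix function $R$ with $R(\infty)=0$. It is respectively arbitrary, symmetric or
skew-symmetric. Its size and its McMillan degree $e$ are given by
$(\rho,e)=(r,d),(r,d),(r+1,2d)$. By Kalman's realization theorem,
\[
 R(z)=C(z-A)^{-1}B,\qquad A\in\C^{e\times e},\quad B,C^t\in\C^{e\times\rho},
\]
where no left eigenvector of $A$ annihilates $B$ and no right eigenvector is
annihilated by $C$. These triples form a principal $\mathrm{GL}_e(\C)$-bundle over
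the space of functions $R$ \cite{Hazewinkel}. If $R^t=\pm R$, uniqueness of the
realization gives a unique invertible matrix $T$ with
\[
 T^t=\pm T,\qquad A^tT=TA,\qquad C^t=TB.
\]
Fixing $T$ reduces the structure group to $\OO(d,\C)$ or $\Sp(2d,\C)$.

In each case the total space is an open subset of a vector space. We estimate the
codimension of its complement. For a fixed $[\xi]\in\CP^{e-1}$, the condition that
$\xi$ be a left eigenvector imposes $e-1$ independent linear conditions on $A$, or
$e-2$ in the skew case. The equation $\xi B=0$ imposes $\rho$ more. The condition
on $C$ is treated in the same way in the first case, and is equivalent to that on
$B$ in the other two. So the complement has complex codimension at least $r$, and
the total space is $(2r-2)$-connected. Up to dimension $2r-2$, the base therefore
has the homotopy groups of $B\UU(d)$, $B\OO(d)$ or $B\Sp(d)$.
\end{proof}

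\section{Morse index and integrability of Jacobi fields}\label{sec:jacobi}
Both remaining theorems use the continuity of the eigenvalues of the Jacobi
operator. It implies that $\Ind$ is lower semicontinuous and $\Nul$ is upper
semicontinuous on $\cH(M)$. It also implies that $\Ind$ is locally constant in any
family on which $\Nul$ is constant.

\subsection{Morse index}
For round spheres, the analogue of the next lemma for the twistor space was proved
by Karpukhin \cite{Karpukhin}.

\begin{lemma}\label{jac:invariance}
Let $\varphi\in\Hor(X)$. The nullity of $\pi\circ\varphi$ does not change if
$\varphi$ is replaced by $g\varphi$ with $g\in\cP$, or by $\delta_t\varphi$ with
$t\ne0$.
\end{lemma}
\begin{proof}
Let $\widetilde\fL$ be the Lie algebra of holomorphic twisted maps
$\C^*\to\fg^\C$. Let $\widetilde\fL_{\ge j}$ consist of those of order at least $j$
at $\lambda=0$. For a smooth local lift $F$ of $\varphi$ to $\cG$, put
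$\dd_F\zeta=\dd\zeta+[F^{-1}\dd F,\zeta]$. The adjoint action of $\cP$ defines a
bundle over $S^2$ with fibre $\widetilde\fL/\widetilde\fL_{\ge0}$. Let
$T_\varphi$ be the space of its smooth sections $\zeta$ with
\begin{equation}\label{jac:linearized}
 \zeta(\infty)=0,\qquad
 (\dd_F\zeta)^{0,1}\in\widetilde\fL_{\ge0},\qquad
 (\dd_F\zeta)^{1,0}\in\widetilde\fL_{\ge-1}.
\end{equation}
Since $\varphi$ is holomorphic and horizontal, these conditions depend neither on
the lift nor on the representative of $\zeta$. Left translation does not change
$F^{-1}\dd F$, and $\delta_t$ acts by an automorphism preserving each
$\widetilde\fL_{\ge j}$. So $\dim T_\varphi$ is invariant under both operations.
Killing fields span each tangent space of $M$. It therefore suffices to identify
$T_\varphi$ with the space of Jacobi fields along $f=\pi\circ\varphi$ that vanish
at $\infty$.

Take $F$ to be the extended frame. A section $\zeta$ has a representative with
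values in $\fg$ for $|\lambda|=1$, unique up to a $\fk$-valued term independent
of $\lambda$. For this representative, the last two conditions in
\eqref{jac:linearized} say that
\begin{equation}\label{jac:form}
 \dd_F\zeta=\lambda^{-1}\beta_\fm'+\beta_\fk+\lambda\beta_\fm''
\end{equation}
for a $\fg$-valued one-form $\beta$. Let $\zeta(1)$ be the value at $\lambda=1$ and
let $\eta=\zeta(1)_\fm$, a vector field along $f$. Under the variation
$F(\cdot,1)\exp(\varepsilon\zeta(1))$ of the frame, the Maurer--Cartan form has
derivative $\beta$. Thus the right side of \eqref{jac:form} is the derivative
$\dot\alpha_\lambda$ of \eqref{flag:connection}. It follows that
$\dd_F\dot\alpha_\lambda=0$ for all $\lambda$. This is the linearized harmonic map
equation, so $\eta$ is a Jacobi field.

If $\eta=0$, we may choose the representative with $\zeta(1)=0$. Then $\beta=0$,
so $\dd_F\zeta=0$ and $\zeta=0$. Conversely, let $\eta$ be a Jacobi field with
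$\eta(\infty)=0$, and vary the frame by $\exp(\varepsilon\eta)$. Then
$\operatorname{Ad}(F)\dot\alpha_\lambda$ is a globally defined closed one-form on
$S^2$. Hence $\dd_F\zeta=\dot\alpha_\lambda$ has a unique solution with
$\zeta(\infty)=0$. This solution is twisted, real for $|\lambda|=1$ and
holomorphic in $\lambda\in\C^*$. It satisfies \eqref{jac:form} and
$\zeta(1)=\eta$.
\end{proof}

\begin{lemma}\label{jac:covers}
A rational map $g$ onto a Helgason sphere has index $(m-1)\iota(g)$ as a map
into $M$.
\end{lemma}
\begin{proof}
Normalize $\kappa=1$, and use the totally geodesic inclusions
$S^2\subset S^{m+1}\subset M$ to split the Jacobi operator. The part tangent to
$S^2$ is nonnegative because $g$ is holomorphic. The part normal to $S^2$ in
$S^{m+1}$ consists of $m-1$ copies of the scalar operator that defines $\iota(g)$.
We show that the part normal to $S^{m+1}$ is nonnegative.

Let $x\in\fm$ be a unit vector tangent to $S^2$. It is conjugate to the highest
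restricted root. So $\operatorname{ad}x$ has eigenvalues among
$0,\pm\mathrm i/2,\pm\mathrm i$ on $\fg^\C$, and $\mathrm i$ has multiplicity $m$.
Under the subalgebra $\mathfrak{su}(2)$ of $S^2$, the space $\fg^\C$ thus has
irreducible summands of dimensions $1$, $2$ and $3$, with exactly $m$ of
dimension $3$. The subalgebra $\mathfrak{so}(m+2)$ of $S^{m+1}$ already contains
$m$ such summands. Hence the normal space of $S^{m+1}$ lies in the sum of the
summands of dimensions $1$ and $2$.

On the first kind the curvature term vanishes. On the second kind it is the scalar
$1/2$, and the curvature of the normal connection along $S^2$ has eigenvalues
$\pm\mathrm i/2$. After complexifying and pulling back by $g$, the index form on
the two eigenbundles is
\[
 \int_{S^2}|\nabla s|^2\,\dd A-\frac12\int_{S^2}|s|^2\,g^*\dd A.
\]
By the Weitzenb\"ock formula, this equals $2\|\nabla^{0,1}s\|^2$ on one eigenbundle
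and $2\|\nabla^{1,0}s\|^2$ on the other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:index}]
By Lemma~\ref{jac:invariance}, the nullity is constant along the paths
\eqref{top:paths}, except possibly at the endpoint $t=0$. The same then holds for
the index. Semicontinuity at $t=0$ gives $\Ind f_0\le\Ind f$ and
$\Nul f_0\ge\Nul f$. If $M$ is not Hermitian, the least index in $\cH_d$ is
therefore attained by a standard map, and Lemma~\ref{jac:covers} gives its value.
\end{proof}

\subsection{Integrability}
\begin{proof}[Proof of Theorem~\ref{main:integrability}]
Integrability for $S^2$ and $\CP^2$ is proved in \cite{GW,LW1}. Conversely, suppose
that all Jacobi fields along all $f\in\cH(M)$ are integrable.

We first recall why the index is then locally constant; see \cite{AS}.
Lyapunov--Schmidt reduction identifies a neighbourhood of $f$ in $\cH(M)$ with the
zero set of a real analytic map on a neighbourhood of $0$ in the space of Jacobi
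fields. Every vector is tangent to a curve in this zero set. The lowest nonzero
Taylor term of the map would vanish on all such vectors, so the map is zero.
Hence $\cH(M)$ is a manifold of dimension $\Nul f$ near $f$. Its tangent vectors are
Jacobi fields, so upper semicontinuity shows that the nullity is locally constant.
The same follows for the index.

Let $M'\to M$ be a totally geodesic immersion. The index in $M$ of a harmonic sphere
in $M'$ is the sum of its index in $M'$ and a normal index. Both terms are lower
semicontinuous and their sum is locally constant. So the index is locally constant
on $\cH(M')$ too.

This excludes $M'=S^3$. Indeed, $\iota(g)=5$ for generic $g\in\Rat_3$, while
$\iota(g)=4$ for some $g\in\Rat_3$ \cite{EK,MR}.

It also excludes $M'=\SU(3)/\SO(3)$. Here $m=1$, so by
Theorem~\ref{main:components} and Lemma~\ref{jac:covers} every component of
$\cH(M')$ contains a map of index zero. On the other hand, the matrices
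$\mathrm i(E_{13}+E_{31})$ and $\mathrm i(E_{23}+E_{32})$ span the tangent plane of a
totally geodesic immersed sphere. The normal vector
$\mathrm i\operatorname{diag}(1,1,-2)$ is fixed by the isotropy group $\SO(2)$, so it
extends to a parallel field along this sphere. It does not commute with the tangent
vectors. Its second variation is therefore negative, and the sphere has positive
index.

It remains to find one of these two spaces in every $M\ne S^2,\CP^2$. In rank one we
use $S^3\subset S^n$ and $\R P^3\subset\CP^n$ for $n\ge3$, and the projective lines
$S^4$ and $S^8$ of the quaternionic and Cayley projective spaces. In higher rank,
choose root vectors for two adjacent simple restricted roots of the noncompact dual
of $\fg$. Together with their images under the Cartan involution, they generate an
invariant split subalgebra of type $A_2$, $B_2$ or $G_2$. Thus one of
$\SU(3)/\SO(3)$, $Q_3$ and $G_2/\SO(4)$ is totally geodesically immersed in $M$.
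The quadric $Q_3$ contains $S^3$, and the long roots of $G_2$ give
$\SU(3)/\SO(3)$ inside $G_2/\SO(4)$. Hence $M$ is $S^2$ or $\CP^2$.
\end{proof}

\end{document}
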